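# The Plancherel theorem for Anosov subgroups in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bunke and Olbrich decomposed $L^2(\Gamma\backslash G)$ for convex cocompact subgroups of rank one Lie groups. We solve the same problem for Anosov subgroups in higher rank, outside a short list of types. The answer is that $L^2(\Gamma\backslash G)$ is unitarily equivalent to $L^2(G)$. The Eisenstein series converge on the unitary axis and give a complete eigenfunction expansion on $\Gamma\backslash G/K$. The key is a new counting theorem, which puts the growth of $\Gamma$ strictly below the half sum of the positive roots. We also show that the result fails in $\mathrm{SL}_3(\mathbb R)$, which disproves a conjecture of Kim, Minsky and Oh.

## 1. Introduction

Let $G$ be a connected real semisimple Lie group with trivial centre and no compact factors. Let $X=G/K$ be its symmetric space and $\mathcal F=G/P$ its Furstenberg boundary. We write $\mathfrak a^+$ for a closed Weyl chamber and $\mu:G\to\mathfrak a^+$ for the Cartan projection. The restricted roots, simple roots and Weyl group are $\Sigma$, $\Pi$ and $W$. The opposition involution is $\iota=-w_0$, and $\rho$ is the half sum of the positive roots, counted with multiplicity. We identify $\mathfrak a^*$ with $\mathfrak a$ by the Killing form.

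Throughout, $\theta\subset\Pi$ is nonempty and $\iota$-invariant. A finitely generated subgroup $\Gamma<G$ is **$\theta$-Anosov** if there are $c,C>0$ with $\alpha(\mu(\gamma))\ge c|\gamma|-C$ for all $\alpha\in\theta$ and $\gamma\in\Gamma$. Here $|\gamma|$ is word length. If $\theta=\Pi$, it is called **Borel Anosov**. In rank one these are the convex cocompact groups. The larger class of **$\theta$-transverse** groups, recalled in §2, contains the Anosov and relatively Anosov groups and all their subgroups.

For $\phi\in\mathfrak a^*$ let $\delta_\phi(\Gamma)$ be the critical exponent of $\sum_\gamma e^{-s\phi(\mu(\gamma))}$. In terms of Quint's growth indicator $\psi_\Gamma$, the inequality $\delta_\rho(\Gamma)\le1$ means $\psi_\Gamma\le\rho$.

### Previous results

In rank one, Bunke and Olbrich [BO] decomposed $L^2(\Gamma\backslash G)$ for convex cocompact $\Gamma$, with a restriction for the Cayley plane. This extended work of Patterson, Lax–Phillips, Perry and others. In higher rank the known results concern the support of the spectrum and the absence of eigenvalues.

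* $L^2(\Gamma\backslash G)$ is tempered if and only if $\delta_\rho(\Gamma)\le1$. This is due to Edwards–Oh [EO] for Zariski dense Borel Anosov groups, and to Lutsko–Weich–Wolf [LWW] in general.
* Kim, Minsky and Oh [KMO] conjectured that $\delta_\rho(\Gamma)\le 1$ for all Zariski dense Borel Anosov groups in higher rank. This was proved in [LWW] unless $\Sigma=A_2$. Wolf [Wo] extended it to $\theta$-Anosov groups when $\theta$ contains two $\iota$-orbits, and lists $A_2$ as open. A criterion in terms of the limit set is in [DKO]. Frączyk–Oh [FO] found non-tempered Zariski dense Anosov subgroups of $\mathrm{SO}(n,2)$; they are not Borel Anosov.
* Weich–Wolf [WW] excluded tempered joint $L^2$-eigenfunctions on noncompact Anosov quotients $\Gamma\backslash X$. An eigenvalue at the bottom of the spectrum is excluded in [EFLO].

These results leave open the measure class of the spectrum, its multiplicities and its generalized eigenfunctions. Temperedness does not determine them. For example, a cocompact lattice of $H=\mathrm{PSL}_2(\mathbb R)$, embedded diagonally in $G=H\times H$, is Borel Anosov with $\delta_\rho=1$. But $L^2(\Gamma\backslash G)$ contains $L^2(H)$, whose continuous spectrum is singular with respect to the Plancherel measure of $G$. To my knowledge, $L^2(\Gamma\backslash G)$ had not been decomposed for any Zariski dense Anosov subgroup of a simple group of higher rank.

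### New results

Put
$$\mathcal U_\theta=\{u\in\mathfrak a^+\setminus\{0\}:\ \iota u=u,\ \ \alpha(u)=0\text{ for }\alpha\in\Pi\setminus\theta\}.$$
The dimension of this cone is the number of $\iota$-orbits in $\theta$. Say that $\theta$ has **root type** if $\mathcal U_\theta$ is the ray through a root. For irreducible $\Sigma$ of rank $n\ge3$, call $\theta$ **exceptional** if it occurs in the following table (Bourbaki numbering).

| $\Sigma$ | root type | other exceptional sets |
|---|---|---|
| $A_n$ | $\{\alpha_1,\alpha_n\}$ | $\{\alpha_2\}$ if $n=3$ |
| $B_n,C_n,BC_n$ | $\{\alpha_1\}$, $\{\alpha_2\}$ | $\{\alpha_3\}$ if $n=3$ |
| $D_n$, $n\ge4$ | $\{\alpha_2\}$ | $\{\alpha_1\}$; also $\{\alpha_3\}$, $\{\alpha_4\}$ if $n=4$ |
| $E_6,E_7,E_8$ | $\{\alpha_2\}$, $\{\alpha_1\}$, $\{\alpha_8\}$ respectively | none |
| $F_4$ | $\{\alpha_1\}$, $\{\alpha_4\}$ | none |

**Theorem A.** *Assume one of the following.*

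*(a) $G$ is simple of real rank at least 3, $\theta$ is not exceptional, and $\Gamma$ is $\theta$-transverse.*

*(b) $G$ has real rank at least 2, $\Sigma\neq A_2$, and $\Gamma$ is Zariski dense and Borel Anosov.*

*Then $\delta_\rho(\Gamma)<1$, and*
$$L^2(\Gamma\backslash G)\cong L^2(G)$$
*as unitary representations of $G$. In case (a), $\delta_\rho(\Gamma)\le1-c$ with $c>0$ depending only on $G$.*

Case (a) needs neither Zariski density nor finite generation. In $\mathrm{PSL}_d(\mathbb R)$ with $d\ge5$ it covers every Anosov type except the projective one.

The decomposition is explicit. Let $\Xi$ be Harish-Chandra's function and $\nu$ the Plancherel measure of $G$. Let $\mathbf c$ be the $\mathbf c$-function, and let $e_\lambda(x,\xi)$ be the plane waves on $X$ (see §2). For $f\in C_c^\infty(G)$ put $f^\Gamma(g)=\sum_\gamma f(\gamma g)$.

**Theorem B.** *Let $\Gamma<G$ be any discrete subgroup with $\sum_\gamma\Xi(\gamma)<\infty$. This holds whenever $\delta_\rho(\Gamma)<1$.*

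*(1) For each irreducible tempered $(\pi,H_\pi)$, the form $(v,v')_\Gamma=\sum_\gamma\langle\pi(\gamma)v,v'\rangle$ converges absolutely on smooth vectors. For $\nu$-almost every $\pi$ it is positive semidefinite, and the associated Hilbert space $M_\pi$ has infinite dimension. Moreover*
$$L^2(\Gamma\backslash G)\cong\int^\oplus M_\pi\otimes\overline{H_\pi}\,d\nu(\pi)\cong L^2(G),\qquad 
\|f^\Gamma\|^2=\int\sum_\gamma\operatorname{tr}\big(\pi(\gamma)\pi(f)\pi(f)^*\big)\,d\nu(\pi).$$

*(2) Up to a null set, $\Gamma$ has a measurable fundamental domain $B$ in $\mathcal F$. For every real $\lambda\in\mathfrak a^*$, the Eisenstein series*
$$E(\lambda,x,\xi)=\sum_{\gamma\in\Gamma} e_\lambda(\gamma x,\xi)$$
*converges absolutely for almost every $\xi$, and in $L^2(B)$. The transform $\mathcal Ef(\lambda,\xi)=\int_{\Gamma\backslash X}f(x)\overline{E(\lambda,x,\xi)}\,dx$ extends to a unitary isomorphism*
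$$L^2(\Gamma\backslash X)\longrightarrow L^2\big(\mathfrak a^+\times B,\ |\mathbf c(\lambda)|^{-2}d\lambda\,d\xi\big).$$
*For each $w\in W$ there is a unique unitary scattering operator $S(w,\lambda)$ on $L^2(B)$ with $S(w,\lambda)E(\lambda,x,\cdot)=E(w\lambda,x,\cdot)$ for all $x$.*

Tensor the equivalence in Theorem A with a representation of $K$ and take $K$-invariants. It follows that the invariant differential operators on every locally homogeneous bundle over $\Gamma\backslash X$ have the same spectral decomposition as over $X$. In particular, the Laplacian on functions has purely absolutely continuous spectrum $[\|\rho\|^2,\infty)$. The irreducible subrepresentations of $L^2(\Gamma\backslash G)$ are exactly the discrete series of $G$, each with infinite multiplicity. The residual and scattering parts found in [BO] do not occur.

The inequality $\delta_\rho<1$ comes from the next theorem. Put
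$$n_\Gamma(a)=\#\{\gamma\in\Gamma:\|\mu(\gamma)-a\|\le1\}.$$

**Theorem C.** *Let $\Gamma$ be $\theta$-transverse and $w\in W$. Suppose that $\langle w\eta,u\rangle>0$ for some $\eta\in\mathfrak a^+$ and $u\in\mathcal U_\theta$. Then*
$$n_\Gamma(a)\le C\,e^{(\rho+w\rho)(a)}\qquad(a\in\mathfrak a^+),$$
*so $\psi_\Gamma\le\rho+w\rho$. Consequently $L^2(\Gamma\backslash G)$ is tempered whenever $\theta$ is not of root type.*

For Anosov groups this contains the temperedness theorems of [LWW, Wo]. It also treats single $\iota$-orbits, and its counting bound uses no spectral theory. For example, if $\Gamma<\mathrm{PSL}_d(\mathbb R)$ is $\{\alpha_k,\alpha_{d-k}\}$-transverse and $k\le d/2$, it gives $\psi_\Gamma(a)\le\sum_{i>k}(a_k-a_i)$.

The exclusion of $A_2$ in Theorem A is necessary.

**Theorem D.** *The fundamental group of every closed oriented surface of genus at least 2 embeds in $G=\mathrm{SL}_3(\mathbb R)$ as a Zariski dense Borel Anosov subgroup $\Gamma$ with $\delta_\rho(\Gamma)>1$. Thus $L^2(\Gamma\backslash G)$ is not tempered, and the Kim–Minsky–Oh conjecture is false.*

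**Scope.** Some exceptions are also needed in (a). A cocompact lattice of $\mathrm{SO}(p,1)$ is $\{\alpha_1\}$-Anosov in $\mathrm{SO}(p,q)$ for $p\ge q\ge3$, with $\delta_\rho=2(p-1)/(p+q-2)\ge1$. I do not claim that every entry of the table is needed for every real form. When $\sum\Xi(\gamma)=\infty$, I do not determine the decomposition.

**Sources of ideas.** Theorem C is a packing argument, suggested by the slim thickenings of Kapovich–Leeb–Porti [KLP2]. Inequality (3.2) is a quantitative form of their lemma on dynamically related flags. Theorem B follows the pattern of Patterson's treatment of Fuchsian groups of small exponent [Pa], of the extension map in [BO], and of the formula for strongly tempered varieties in [SV]. The length contraction behind Theorem D is an instance of Q. Li's domination theorem for nilpotent Higgs bundles [Li], and I give a direct proof. Yao–Zhang [YZ] study a related deformation along which lengths increase.

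## 2. Notation and standard facts

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, with involution $\Theta$. Let $P=MAN$, let $\bar N$ be opposite to $N$, and put $o=K\in X$. Write $g=k_ge^{\mu(g)}l_g$ with $k_g,l_g\in K$. We use representatives in $K$ for elements of $W$.

Let $P_\theta\supset P$ be the parabolic subgroup whose Levi factor has simple roots $\Pi\setminus\theta$. Two points of $G/P_\theta$ are *transverse* if they form a pair in the $G$-orbit of $(P_\theta,w_0P_\theta)$. In particular, if $gP_\theta$ is transverse to $w_0P_\theta$, then $g\in\bar NP_\theta$.

A discrete subgroup $\Gamma$ is **$\theta$-transverse** if:

* $\alpha(\mu(\gamma))\to\infty$ as $\gamma\to\infty$ in $\Gamma$, for every $\alpha\in\theta$;
* any two distinct limits of sequences $k_{\gamma_n}P_\theta$, with $\gamma_n\to\infty$ in $\Gamma$, are transverse.

Every $\theta$-Anosov group is $\theta$-transverse [KLP1].

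Let $d\xi$ be the $K$-invariant probability measure on $\mathcal F$. Define the cocycle $\sigma$ by $gk\in Ke^{\sigma(g,kP)}N$ for $k\in K$. The Jacobian of $g$ at $\xi$ is $e^{-2\rho(\sigma(g,\xi))}$. Put
$$e_\lambda(go,\xi)=e^{-(\rho+i\lambda)(\sigma(g^{-1},\xi))},\qquad \Xi(g)=\int_{\mathcal F}e_0(go,\xi)\,d\xi .$$

We use the following classical facts.

**(F1)** (Harish-Chandra.) We have $\Xi(g)=\Xi(g^{-1})\le C(1+\|\mu(g)\|)^de^{-\rho(\mu(g))}$ for some $C,d$. Also $\Xi(g_1gg_2)\le C'\,\Xi(g)$ for $g_1,g_2$ in a compact set.

**(F2)** (Tits [Ti].) For each $\alpha\in\Pi$ there is an irreducible real representation $\tau$ whose highest restricted weight $\chi$ is a positive multiple of the fundamental weight of $\alpha$. Its highest weight space is a line preserved by $P_{\{\alpha\}}$. Every other weight has the form $\chi-\alpha-\sum_{\beta\in\Pi} n_\beta\beta$ with $n_\beta\ge0$. There is a $K$-invariant inner product for which the weight spaces are orthogonal, so that $\|\tau(g)\|=e^{\chi(\mu(g))}$.

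**(F3)** ([CHH].) If $\pi$ is tempered and $v,v'$ are $K$-finite, then
$$|\langle\pi(g)v,v'\rangle|\le(\dim\langle Kv\rangle\dim\langle Kv'\rangle)^{1/2}\,\Xi(g)\|v\|\|v'\|.$$

**(F4)** ([He, Ch. II, III].) Let $\lambda$ be real.

* The kernel $\varphi_\lambda(x,y)=\int e_\lambda(x,\xi)\overline{e_\lambda(y,\xi)}\,d\xi$ is $W$-invariant in $\lambda$, and $\varphi_0(go,g'o)=\Xi(g^{-1}g')$.
* The Poisson transform $\Phi\mapsto\int e_\lambda(\cdot,\xi)\Phi(\xi)\,d\xi$ is injective on $L^2(\mathcal F)$. By convolution on $K$, it is then injective on $L^1(\mathcal F)$.
* For $h\in C_c^\infty(X)$, the transform $\tilde h(\lambda,\xi)=\int_Xh\,\overline{e_\lambda(\cdot,\xi)}$ decreases rapidly in $\lambda$, uniformly in $\xi$. With $d\lambda$ suitably normalized, $h\mapsto\tilde h$ is an isometry into $L^2(\mathfrak a^+\times\mathcal F,|\mathbf c|^{-2}d\lambda\,d\xi)$. The density $|\mathbf c|^{-2}$ has polynomial growth.

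## 3. The counting theorem

For $\eta\in\mathfrak a^+$ define $Y_\eta:\mathcal F\to\mathfrak p$ by $Y_\eta(kP)=\operatorname{Ad}(k)\eta$ for $k\in K$.

**Lemma 3.1.** *For all $a,u,\eta\in\mathfrak a^+$ and $\xi\in\mathcal F$,*
$$\langle Y_\eta(e^a\xi),u\rangle\ge\langle Y_\eta(\xi),u\rangle .$$

*Proof.* For $Y\in\mathfrak p$, let $R_Y$ be the nonnegative square root of the operator $(\operatorname{ad}Y)^2$ on $\mathfrak p$. We claim that
$$\tfrac{d}{dt}\big|_{t=0}Y_\eta(e^{tZ}\xi)=R_{Y_\eta(\xi)}Z\qquad(Z\in\mathfrak p).\tag{3.1}$$
By $K$-equivariance we may take $\xi=P$. Both sides are linear in $Z$ and vanish on $\mathfrak a$. Let $Z=Z_\alpha-\Theta Z_\alpha$ with $Z_\alpha\in\mathfrak g_\alpha$ and $\alpha>0$. Modulo $\mathfrak n$, this equals $-(Z_\alpha+\Theta Z_\alpha)\in\mathfrak k$. So the left side is
$$[\eta,Z_\alpha+\Theta Z_\alpha]=\alpha(\eta)Z=R_\eta Z.$$
This proves (3.1).

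It now suffices to show that $\langle R_Ya,u\rangle\ge0$ for every $Y\in\mathfrak p$. The identity $|x|=\frac2\pi\int_0^\infty(1-\cos tx)\,t^{-2}dt$ gives
$$\langle R_Ya,u\rangle=\frac2\pi\int_0^\infty\Big(\langle a,u\rangle-\operatorname{Re}\langle e^{it\operatorname{ad}Y}a,u\rangle\Big)\frac{dt}{t^2},$$
where the Killing form is extended bilinearly to $\mathfrak g_{\mathbb C}$.

The operator $e^{it\operatorname{ad}Y}$ belongs to the compact group $G_c$ with Lie algebra $\mathfrak k\oplus i\mathfrak p$. Extend $\mathfrak a$ to a $\Theta$-stable Cartan subalgebra, and order its roots compatibly with $\mathfrak a^+$. Then $a$ and $u$ are both dominant. By Kostant's convexity theorem [Ko], the projection of $\operatorname{Ad}(G_c)a$ to the complexified Cartan subalgebra is the convex hull of the Weyl orbit of $a$. On that hull, the pairing with the dominant vector $u$ is largest at $a$. So the integrand is nonnegative. ∎

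Fix $u\in\mathcal U_\theta$. Call $g$ *regular* if $\alpha(\mu(g))>0$ for all $\alpha\in\theta$. For such $g$ put
$$U(g)=\operatorname{Ad}(k_g)u.$$
This is a continuous function of the point $k_gP_\theta$, which is determined by $g$. Since $g^{-1}=(l_g^{-1}w_0)\,e^{\iota\mu(g)}\,(w_0^{-1}k_g^{-1})$ and $w_0u=-u$, we have
$$U(g^{-1})=-\operatorname{Ad}(l_g^{-1})u.$$
Lemma 3.1, applied to $a=\mu(g)$ and the point $l_g\xi$, therefore says
$$\langle Y_\eta(g\xi),U(g)\rangle+\langle Y_\eta(\xi),U(g^{-1})\rangle\ge0 .\tag{3.2}$$

**Lemma 3.2.** *Let $\Gamma$ be $\theta$-transverse and $\varepsilon>0$. There is a finite set $F\subset\Gamma$ with the following property. If $\gamma\in\Gamma$, $h\in\Gamma\setminus F$ and $\|\mu(\gamma h)-\mu(\gamma)\|\le2$, then $\gamma$ and $h$ are regular and $\|U(h)-U(\gamma^{-1})\|<\varepsilon$.*

*Proof.* Otherwise there are counterexamples $(\gamma_n,h_n)$ with $h_n\to\infty$. The triangle inequality in $X$ gives $\|\mu(h_n)\|\le2\|\mu(\gamma_n)\|+2$, so $\gamma_n\to\infty$. Hence both elements are eventually regular, and $\|U(h_n)-U(\gamma_n^{-1})\|\ge\varepsilon$.

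Pass to a subsequence with $k_{h_n}\to k$ and $l_{\gamma_n}\to l$. The limit points $kP_\theta$ and $l^{-1}w_0P_\theta$ are distinct, hence transverse. Thus $lk\in\bar NP_\theta$.

Take $\alpha\in\theta$ and $\tau,\chi$ as in (F2). Let $p$ be the orthogonal projection onto the highest weight line. Then $p\,\tau(lk)\,p\ne0$, because $P_\theta$ preserves that line and $p\,\tau(\bar n)=p$ for $\bar n\in\bar N$. Also $e^{-\chi(a)}\tau(e^a)\to p$ when $a\in\mathfrak a^+$ and $\alpha(a)\to\infty$. Therefore
$$\frac{\|\tau(\gamma_nh_n)\|}{\|\tau(\gamma_n)\|\,\|\tau(h_n)\|}\longrightarrow\|p\,\tau(lk)\,p\|>0 .$$
So $\chi(\mu(\gamma_nh_n))-\chi(\mu(\gamma_n))=\chi(\mu(h_n))+O(1)$ tends to infinity. This contradicts the hypothesis. ∎

**Proof of the bound in Theorem C.** Put $c=\frac12\langle w\eta,u\rangle>0$ and
$$V=\{\xi\in\mathcal F:\langle Y_\eta(\xi),u\rangle>c\},\qquad T_\gamma=k_\gamma e^{\mu(\gamma)}V.$$
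The set $V$ is an open neighbourhood of $wP$. We bound the volume of the sets $T_\gamma$ from below and their overlap from above.

*Volume.* The map $Z\mapsto e^ZwP$ is a chart of $\mathcal F$, defined on
$$\operatorname{Ad}(w)\bar{\mathfrak n}=\bigoplus_{\alpha\in w\Sigma^+}\mathfrak g_{-\alpha}.$$
In this chart $e^a$ acts as $\operatorname{Ad}(e^a)$. Let $\mathcal B$ be a product of small balls centred at $0$ in these root spaces, with image in $V$. For $a\in\mathfrak a^+$,
$$\operatorname{vol}\big(\mathcal B\cap\operatorname{Ad}(e^a)\mathcal B\big)=\operatorname{vol}(\mathcal B)\exp\Big(-\sum_{\alpha\in\Sigma^+\cap w\Sigma^+}(\dim\mathfrak g_\alpha)\,\alpha(a)\Big).$$
The sum equals $(\rho+w\rho)(a)$. On $\mathcal B$, the measure $d\xi$ is comparable to Lebesgue measure. Hence
$$\operatorname{vol}(T_\gamma)\ge c'e^{-(\rho+w\rho)(\mu(\gamma))}.\tag{3.3}$$

*Overlap.* Take $F=F^{-1}$ from Lemma 3.2 with $\varepsilon=c/\|\eta\|$. Suppose that $\gamma,\gamma'$ are counted by $n_\Gamma(a)$, that $h=\gamma^{-1}\gamma'\notin F$, and that $\xi\in T_\gamma\cap T_{\gamma'}$. Lemma 3.2 applies to both $(\gamma,h)$ and $(\gamma',h^{-1})$.

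Since $T_\gamma=\gamma l_\gamma^{-1}V$, the assumption on $\xi$ means
$$\langle Y_\eta(\gamma^{-1}\xi),U(\gamma^{-1})\rangle<-c,\qquad\langle Y_\eta(\gamma'^{-1}\xi),U(\gamma'^{-1})\rangle<-c .$$
Put $\zeta=\gamma'^{-1}\xi$, so that $h\zeta=\gamma^{-1}\xi$. By Lemma 3.2,
$$\langle Y_\eta(h\zeta),U(h)\rangle<0,\qquad\langle Y_\eta(\zeta),U(h^{-1})\rangle<0 .$$
This contradicts (3.2).

So each point of $\mathcal F$ lies in at most $|F|$ of the sets $T_\gamma$ with $\|\mu(\gamma)-a\|\le1$. Their volumes add up to at most $|F|$, and (3.3) gives the bound. ∎

## 4. The gap below $\rho$

Say that $u\in\mathcal U_\theta$ *cuts* the chamber $w\mathfrak a^+$ if the hyperplane $u^\perp$ meets its interior. Then the bound of Theorem C applies to $w$. It also applies to $ww_0$, since $ww_0\mathfrak a^+=-w\mathfrak a^+$. As $ww_0\rho=-w\rho$, we obtain
$$n_\Gamma(a)\le C\,e^{\rho(a)-|(w\rho)(a)|}\qquad\text{whenever $u$ cuts }w\mathfrak a^+.\tag{4.1}$$

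If $\theta$ is not of root type, some $u\in\mathcal U_\theta$ is not proportional to a root. Then $u^\perp$ is not a wall, so $u$ cuts some chamber. Thus $\delta_\rho(\Gamma)\le1$, and $L^2(\Gamma\backslash G)$ is tempered by [LWW]. This completes the proof of Theorem C.

For such a $u$, call a root $\beta$ *good* if the plane spanned by $u$ and $\beta$ contains no root outside $\mathbb R\beta$.

**Lemma 4.1.** *If the good roots span $\mathfrak a$, then there is $c>0$ such that $\delta_\rho(\Gamma)\le1-c$ for all $\theta$-transverse $\Gamma$.*

*Proof.* Let $\beta$ be good. The subspace $u^\perp\cap\beta^\perp$ is contained in no wall other than $\beta^\perp$, so it contains a point $z$ lying on no other wall. The two chambers containing $z$ are $w\mathfrak a^+$ and $s_\beta w\mathfrak a^+$ for some $w$. Both are cut by $u$, since $u^\perp\ne\beta^\perp$. The difference $w\rho-s_\beta w\rho$ is a nonzero multiple of $\beta$.

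Hence the forms $w\rho$ that occur in (4.1) span $\mathfrak a^*$. The maximum of their absolute values is a norm, so it is at least $c\rho$ for some $c>0$. Now (4.1) gives $n_\Gamma(a)\le Ce^{(1-c)\rho(a)}$. ∎

**Lemma 4.2.** *Let $\Sigma$ be irreducible of rank at least 3, and let $\theta$ be non-exceptional. Then some $u\in\mathcal U_\theta$ is not proportional to a root and has good roots spanning $\mathfrak a$.*

*Proof.* We first note:

(†) If an additive subgroup $\mathfrak e\subset\mathfrak a$ does not contain $\Sigma$, then $\Sigma\setminus\mathfrak e$ spans $\mathfrak a$.

Indeed, let $\mathfrak v$ be its span. Suppose that $\alpha\in\Sigma\cap\mathfrak e$ is not orthogonal to some $\beta\in\Sigma\setminus\mathfrak e$. Then $s_\alpha\beta\in\Sigma\setminus\mathfrak e$, so $\alpha\in\mathfrak v$. Thus $\Sigma\subset\mathfrak v\cup\mathfrak v^\perp$, and irreducibility gives $\mathfrak v=\mathfrak a$.

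Call a plane spanned by roots a *root plane*. If $u$ lies in at most one root plane, then all roots outside that plane are good, and (†) applies. Two distinct root planes meet in at most a line. So if $\dim\mathcal U_\theta\ge2$, a generic $u$ works.

We may therefore assume that $\mathcal U_\theta$ is the ray through $u$, and that $u$ lies in at least two root planes. By hypothesis, $u$ is not proportional to a root.

*Types $A,D,E$.* Scale so that roots have squared length 2 and $\|u\|^2=4$. Let $\mathfrak e\neq\mathfrak e'$ be any two root planes containing $u$. The roots in $\mathfrak e+\mathfrak e'$ form a system of type $A_1^3$, $A_1\times A_2$ or $A_3$. In the first two types, any two root planes meet in a root line, so the type is $A_3$.

Write $A_3=\{\pm e_i\pm e_j\}\subset\mathbb R^3$. Its root planes are the coordinate planes and the planes $x_1\pm x_2\pm x_3=0$. Two of them meet in a root line unless both are coordinate planes. Hence $\Sigma\cap\mathfrak e=\{\pm\beta_1,\pm\beta_2\}$, with $\beta_1\perp\beta_2$ and $u=\beta_1+\beta_2$.

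It follows that $\langle\beta,u\rangle$ is an integer for every root $\beta$, and equals $\pm2$ if $\beta$ is not good. If some $\langle\beta,u\rangle$ is odd, apply (†) to the subgroup of vectors that pair evenly with $u$. Otherwise $u/2$ is a dominant weight of length 1, hence minuscule. The squared lengths of the minuscule weights are
$$\tfrac{k(n+1-k)}{n+1}\ \ (A_n),\qquad 1\text{ and }\tfrac n4\ \ (D_n),\qquad\tfrac43\ \ (E_6),\qquad\tfrac32\ \ (E_7).$$
The value 1 occurs only in the cases listed in the table.

*Types $B_n,C_n,BC_n$.* Here $u=e_1+\dots+e_k$ with $k\ge3$ and $n\ge4$. Every root has at most two nonzero coordinates. If $k\ge4$, the roots proportional to $e_1,\dots,e_n$ are good. If $k=3$, the roots $e_i\pm e_j$ with $i\le3<j$ are good. In both cases the reason is that $xu+y\beta$ has at least three nonzero coordinates when $x\ne0$. These roots span.

*Type $F_4$.* Here $u$ is the second or third fundamental weight. The symmetry of the Coxeter diagram permutes the root lines and exchanges these two rays, so we may take the third. It is $W$-conjugate to $e_1+e_2+e_3$, and we replace it by this vector. A root either has at most two nonzero coordinates or has four coordinates of equal absolute value. For $x\ne0$, the vector $(x+y,x,x,\pm y)$ is of neither kind. So the roots $e_i\pm e_4$ with $i\le3$ are good, and they span. ∎

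**Proof that $\delta_\rho(\Gamma)<1$ in Theorem A.** Case (a) follows from Lemmas 4.1 and 4.2.

For case (b) we use the following strict convexity theorem.

> If $\Gamma$ is Zariski dense and Borel Anosov, and $\phi_1\ne\phi_2$ satisfy $\delta_{\phi_1}=\delta_{\phi_2}=1$, then $\delta_{(\phi_1+\phi_2)/2}<1$.

This is [CZZ, Corollary 1.6], in the version for general $G$ given in the body of that paper. Its divergence hypothesis holds for Anosov groups by [Sa, Corollary 5.7.2].

Under (b), $\Pi$ has at least two $\iota$-orbits, so some $u\in\mathcal U_\Pi$ cuts a chamber $w\mathfrak a^+$. This chamber is not $\pm\mathfrak a^+$. So $\phi_\pm=\rho\pm w\rho$ are distinct nonzero sums of positive roots. The Anosov property gives $\phi_\pm(\mu(\gamma))\ge c\|\mu(\gamma)\|-C$, and then (4.1) gives $\delta_{\phi_\pm}\le1$.

If both exponents equal 1, strict convexity gives $\delta_\rho<1$. If, say, $\delta_{\phi_+}<1$, then $n_\Gamma(a)\le Ce^{\phi_+(a)-\varepsilon\|a\|}$ for some $\varepsilon>0$. Taking the geometric mean with $n_\Gamma(a)\le Ce^{\phi_-(a)}$ again gives $\delta_\rho<1$. ∎

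By (F1), $\delta_\rho(\Gamma)<1$ implies $\sum\Xi(\gamma)<\infty$. So the rest of Theorem A follows from Theorem B.

## 5. The Plancherel decomposition

In §§5–6, $\Gamma$ is any discrete subgroup with $\sum\Xi(\gamma)<\infty$. The following lemma will give the multiplicities.

**Lemma 5.1.** *There are $g_n\in G$ with $\sum_{\gamma\ne e}\Xi(g_n^{-1}\gamma g_n)\to0$.*

*Proof.* Let $\pi_0(g)v(\xi)=e_0(go,\xi)\,v(g^{-1}\xi)$ be the unitary representation of $G$ on $L^2(\mathcal F)$. Then $\Xi(g)=\langle\pi_0(g)1,1\rangle$. Fix $H$ in the interior of $\mathfrak a^+$ and put $v_t=\pi_0(e^{tH})1$. The probability measure $v_t^2\,d\xi$ is the image of $d\xi$ under $e^{tH}$, so it tends to the Dirac mass at $P$ as $t\to\infty$.

We have
$$\int_K\Xi(e^{-tH}k^{-1}\gamma ke^{tH})\,dk=\int_{\mathcal F}e_0(\gamma o,\xi)\,c_t(\gamma^{-1}\xi,\xi)\,d\xi,\tag{5.1}$$
where
$$c_t(\xi',\xi)=\int_Kv_t(k^{-1}\xi')\,v_t(k^{-1}\xi)\,dk.$$
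By Cauchy–Schwarz, $0\le c_t\le1$.

Suppose $\xi'\neq\xi$. In a $K$-invariant metric, take a ball $O$ about $P$ of radius less than $d(\xi,\xi')/2$. For each $k$, one of $k^{-1}\xi$ and $k^{-1}\xi'$ lies outside $O$. Hence
$$c_t(\xi',\xi)\le2\|v_t\|_{L^2(\mathcal F\setminus O)}\longrightarrow0.$$

The group $G$ acts faithfully and analytically on the connected manifold $\mathcal F$. So each $\gamma\ne e$ fixes only a null set. Also $\sum_\gamma\int e_0(\gamma o,\xi)\,d\xi=\sum_\gamma\Xi(\gamma)<\infty$. By dominated convergence, the sum of (5.1) over $\gamma\ne e$ tends to 0. Take $g_n=k_ne^{nH}$ with suitable $k_n\in K$. ∎

**Proof of Theorem B(1).** Let $\Delta_K\ge0$ be the Casimir element of $K$, and put $D=(1+\Delta_K)^m$. It acts on the $K$-type $\tau$ by a scalar $D_\tau\ge1$. Choose $m$ so large that $C_0=\sum_\tau(\dim\tau)^2D_\tau^{-2}$ is finite.

A vector in the $\tau$-isotypic subspace of a representation generates a $K$-module of dimension at most $(\dim\tau)^2$. So (F3) and Cauchy–Schwarz give, for every tempered $\pi$,
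$$\|\pi(D)^{-1}\pi(g)\pi(D)^{-1}\|\le C_0\,\Xi(g).\tag{5.2}$$
Hence the series
$$A_\pi=\sum_{\gamma\in\Gamma}\pi(D)^{-1}\pi(\gamma)\pi(D)^{-1}$$
converges in operator norm, uniformly in $\pi$. For smooth vectors, $(v,v')_\Gamma$ converges absolutely and equals $\langle A_\pi\pi(D)v,\pi(D)v'\rangle$.

Apply this to the left regular representation $L$. For $f\in C_c^\infty(G)$, unfolding gives
$$\|f^\Gamma\|^2=\sum_\gamma\langle L(\gamma)f,f\rangle=\langle A_LL(D)f,L(D)f\rangle .\tag{5.3}$$
The space $L(D)C_c^\infty(G)$ contains all left $K$-finite test functions, so it is dense in $L^2(G)$. Thus $A_L\ge0$. The functions $f^\Gamma$ are dense in $L^2(\Gamma\backslash G)$. Therefore the map
$$f^\Gamma\longmapsto A_L^{1/2}L(D)f$$
extends to a unitary map from $L^2(\Gamma\backslash G)$ onto the closure of the range of $A_L$. It commutes with right translations.

The Plancherel isomorphism $f\mapsto(\pi(f))_\pi$ identifies $L^2(G)$ with $\int^\oplus H_\pi\otimes\overline{H_\pi}\,d\nu$. It identifies $A_L$ with $\int^\oplus A_\pi\otimes1\,d\nu$. So $A_\pi\ge0$ almost everywhere, and
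$$L^2(\Gamma\backslash G)\cong\int^\oplus(\ker A_\pi)^\perp\otimes\overline{H_\pi}\,d\nu(\pi).$$
The map $v\mapsto A_\pi^{1/2}\pi(D)v$ identifies $M_\pi$ with $(\ker A_\pi)^\perp$. Formula (5.3) becomes the stated formula for $\|f^\Gamma\|^2$.

Let $v_1,\dots,v_r\in H_\pi$ be orthonormal smooth vectors. By (5.2) and Lemma 5.1,
$$(\pi(g_n)v_i,\pi(g_n)v_j)_\Gamma=\delta_{ij}+\sum_{\gamma\ne e}\langle\pi(g_n^{-1}\gamma g_n)v_i,v_j\rangle\longrightarrow\delta_{ij}.$$
So $\dim M_\pi\ge r$. Thus $M_\pi$, like $H_\pi$, is separable and of infinite dimension. The decompositions of $L^2(\Gamma\backslash G)$ and $L^2(G)$ have the same measure and the same multiplicities, so these representations are equivalent. ∎

## 6. Eisenstein series

We prove Theorem B(2).

**The fundamental domain.** Put $j(\gamma,\xi)=e^{-\rho(\sigma(\gamma,\xi))}$. Since $\int j(\gamma,\xi)\,d\xi=\Xi(\gamma)$, the sum $\sum_\gamma j(\gamma,\xi)$ is finite for almost every $\xi$. For such $\xi$, the maximum over $\gamma$ is attained, and only finitely often. By the cocycle identity, the set
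$$\{\xi: j(\gamma,\xi)\le1\text{ for all }\gamma\in\Gamma\}$$
meets almost every orbit in a nonempty finite set. Choose the least point of each such set in a Borel linear order on $\mathcal F$. The action is free almost everywhere, so this gives a fundamental domain $B$.

**Convergence.** The cocycle identity gives
$$e_\lambda(gx,g\xi)=e^{(\rho+i\lambda)(\sigma(g,\xi))}\,e_\lambda(x,\xi).\tag{6.1}$$
So for real $\lambda$, the density $e_\lambda(x,\xi)\overline{e_\lambda(y,\xi)}\,d\xi$ is invariant under the simultaneous action of $G$ on $x,y,\xi$. Unfolding gives
$$\int_BE(\lambda,x,\xi)\overline{E(\lambda,y,\xi)}\,d\xi=\sum_{\gamma\in\Gamma}\varphi_\lambda(x,\gamma y).\tag{6.2}$$

To justify this, first take $\lambda=0$. All terms are then positive, and the right side is finite by (F1). So $E(0,o,\cdot)\in L^2(B)$. For real $\lambda$ and $x$ in a compact set, we have $|e_\lambda(\gamma x,\xi)|\le Ce_0(\gamma o,\xi)$. This gives the asserted convergence and (6.2) in general. It also shows that $(\lambda,x)\mapsto E(\lambda,x,\cdot)\in L^2(B)$ is continuous.

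**Isometry.** Let $f=h^\Gamma$ with $h\in C_c^\infty(X)$, and put $h_\gamma=h\circ\gamma^{-1}$. Then $\mathcal Ef=\int_Xh\,\overline E$, and (6.2) gives
$$\|\mathcal Ef(\lambda,\cdot)\|_{L^2(B)}^2=\sum_\gamma\big\langle\tilde h(\lambda,\cdot),\tilde h_\gamma(\lambda,\cdot)\big\rangle_{L^2(\mathcal F)}.$$
By (6.1), the term indexed by $\gamma$ is at most $\Xi(\gamma)\sup_\xi|\tilde h(\lambda,\xi)|^2$ in absolute value. So we may integrate term by term against $|\mathbf c(\lambda)|^{-2}d\lambda$. By (F4) the result is $\sum_\gamma\langle h,h_\gamma\rangle=\|f\|^2$.

**Density.** We claim that for each real $\lambda$, the functions $E(\lambda,x,\cdot)$ with $x\in X$ span a dense subspace of $L^2(B)$. Suppose that $\phi\in L^2(B)$ satisfies $\int_BE(\lambda,x,\xi)\phi(\xi)\,d\xi=0$ for all $x$. Extend $\phi$ to $\mathcal F$ by
$$\Phi(\gamma\xi)=e^{(\rho-i\lambda)(\sigma(\gamma,\xi))}\phi(\xi)\qquad(\xi\in B,\ \gamma\in\Gamma).$$
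Then $\|\Phi\|_{L^1}=\int_BE(0,o,\xi)|\phi(\xi)|\,d\xi<\infty$. By (6.1),
$$\int_{\mathcal F}e_\lambda(x,\xi)\Phi(\xi)\,d\xi=\int_BE(\lambda,x,\xi)\phi(\xi)\,d\xi=0 .$$
The Poisson transform is injective, so $\phi=0$. This proves the claim.

The right side of (6.2) is $W$-invariant in $\lambda$. Together with the claim, this gives the existence, uniqueness and unitarity of $S(w,\lambda)$.

**Surjectivity.** Let $\Psi$ be orthogonal to the range of $\mathcal E$. Convolving $f$ with a function in $C_c^\infty(K\backslash G/K)$ multiplies $\mathcal Ef$ by the spherical transform of that function. These transforms are dense in $C_0(\mathfrak a^+)$, by Stone–Weierstrass. So for each test function $f$,
$$\langle\mathcal Ef(\lambda,\cdot),\Psi(\lambda,\cdot)\rangle_{L^2(B)}=0\quad\text{for almost every }\lambda.$$
Let $f$ run through countably many approximate Dirac masses, centred at a dense set of points. By continuity, for almost every $\lambda$ the function $\Psi(\lambda,\cdot)$ is orthogonal to every $\overline{E(\lambda,x,\cdot)}$. Hence $\Psi=0$.

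This completes the proofs of Theorems B and A. ∎

## 7. The counterexample in $\mathrm{SL}_3(\mathbb R)$

In this group $\rho(a)=a_1-a_3$. Let $(S,g_0)$ be a closed oriented hyperbolic surface. Choose a square root of its canonical bundle $\mathcal K$. Choose a nonzero holomorphic section $q$ of $\mathcal K^{3/2}$, which exists by Riemann–Roch.

**A shorter metric.** Let $\Delta_0\le0$ be the Laplacian of $g_0$, and consider
$$\Delta_0f=e^{2f}-1+2\varepsilon^2|q|_{g_0}^2e^{-f}.\tag{7.1}$$
The linearization at $(\varepsilon,f)=(0,0)$ is the invertible operator $\Delta_0-2$. So for small $\varepsilon$ there is a smooth solution $f$, which tends to 0 in $C^2$ as $\varepsilon\to0$.

The solution satisfies $\Delta_0f-bf\ge0$, where $b=(e^{2f}-1)/f>0$. By the strong maximum principle, either $f<0$ everywhere or $f$ is a nonnegative constant. For $\varepsilon\ne0$, the second alternative contradicts (7.1). Hence
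$$g:=e^{2f}g_0\le\kappa^2g_0\qquad\text{for some }\kappa<1.$$
In a local coordinate write $g=e^{2\phi}|dz|^2$ and $q=q(z)\,dz^{3/2}$. Then (7.1) reads
$$4\phi_{z\bar z}=e^{2\phi}+2\varepsilon^2|q(z)|^2e^{-\phi}.\tag{7.2}$$

**A flat connection.** Define the local 1-forms
$$\zeta=e^\phi dz,\qquad i\omega=\tfrac12(\partial\phi-\bar\partial\phi),\qquad v=\varepsilon e^{-\phi/2}\,\overline{q(z)}\,d\bar z.$$
On functions $(s,t)$ with values in $\mathbb C\oplus\mathbb R=\mathbb R^3$, define the real-linear connection
$$\nabla(s,t)=\Big(ds+i\omega s+\tfrac12\zeta\bar s+tv,\ \ dt-\operatorname{Re}(\bar vs)\Big).$$
Under a change of coordinate with $(dz'/dz)^{1/2}=re^{i\vartheta}$, we have
$$\zeta'=e^{2i\vartheta}\zeta,\qquad v'=e^{i\vartheta}v,\qquad\omega'=\omega-d\vartheta.$$
So $\nabla$ is a global connection on the oriented Euclidean bundle with transition maps $(s,t)\mapsto(e^{i\vartheta}s,t)$. Its connection form is traceless.

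Since $\zeta\wedge\bar v=0$, the curvature of $\nabla$ sends $(s,t)$ to
$$\big(\Omega_1s+\tfrac12\Omega_2\bar s+\Omega_3t,\ \ -\operatorname{Re}(\overline{\Omega_3}\,s)\big),$$
where
$$\Omega_1=i\,d\omega+\tfrac14\zeta\wedge\bar\zeta-\tfrac12v\wedge\bar v,\qquad\Omega_2=d\zeta+2i\omega\wedge\zeta,\qquad\Omega_3=dv+i\omega\wedge v.$$
We have $d\zeta=\bar\partial\phi\wedge\zeta$, so $\Omega_2=0$. Since $q$ is holomorphic, $dv=-\frac12\partial\phi\wedge v$, so $\Omega_3=0$. Finally, by (7.2),
$$\Omega_1=\big(-\phi_{z\bar z}+\tfrac14e^{2\phi}+\tfrac12\varepsilon^2|q(z)|^2e^{-\phi}\big)\,dz\wedge d\bar z=0.$$
So $\nabla$ is flat. Let $\varrho_\varepsilon:\pi_1(S)\to\mathrm{SL}_3(\mathbb R)$ be its holonomy.

For $\varepsilon=0$, the holonomy is the direct sum of the trivial representation and a lift to $\mathrm{SL}_2(\mathbb R)$ of the uniformizing representation. This is Borel Anosov. The Anosov property is open [La, GW]. So we may fix a small $\varepsilon\ne0$ for which $\varrho=\varrho_\varepsilon$ is Borel Anosov, and in particular discrete and faithful. Let $\Gamma$ be its image.

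**Growth.** The terms of $\nabla$ involving $\omega$ and $v$ are skew-symmetric. The symmetric part is $(s,t)\mapsto(\frac12\zeta\bar s,0)$, which has norm $\frac12$ on $g$-unit tangent vectors. So parallel transport along a path of $g$-length $\ell$ has norm at most $e^{\ell/2}$, and so does its inverse. With $x_0\in\mathbb H^2$ a lift of the base point, this gives
$$\rho\big(\mu(\varrho(\gamma))\big)=\log\big(\|\varrho(\gamma)\|\,\|\varrho(\gamma)^{-1}\|\big)\le\kappa\,d_{\mathbb H^2}(x_0,\gamma x_0).\tag{7.3}$$
The critical exponent of $\pi_1(S)$ on $\mathbb H^2$ is 1. Therefore
$$\delta_\rho(\Gamma)\ge1/\kappa>1,$$
and $L^2(\Gamma\backslash G)$ is not tempered by [LWW].

**Zariski density.** Let $\ell_0(\gamma)$ be the hyperbolic translation length of $\gamma$. Let $\ell_\varrho(\gamma)$ be the logarithm of the ratio of the largest to the smallest modulus of an eigenvalue of $\varrho(\gamma)$. The Anosov property and (7.3) give
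$$c\,\ell_0\le\ell_\varrho\le\kappa\,\ell_0\qquad\text{for some }c>0.$$

Suppose that $\Gamma$ is not Zariski dense. A proper connected subgroup of $\mathrm{SL}_3(\mathbb R)$ preserves a line, a plane or a nondegenerate quadratic form. So a finite index subgroup $\Gamma'<\pi_1(S)$ preserves one of these. We construct $j:\Gamma'\to\operatorname{Isom}(\mathbb H^2)$ with translation lengths $\ell_\varrho$ or $\frac12\ell_\varrho$.

* A preserved quadratic form must be indefinite, since $\Gamma$ is unbounded. The action on the associated hyperbolic plane has translation lengths $\frac12\ell_\varrho$.
* Suppose that a plane $V$ is preserved. A nontrivial commutator acts trivially on $\mathbb R^3/V$, so its attracting eigenline lies in $V$. The Anosov limit map $\partial\Gamma'\to\mathbb{RP}^2$ is continuous and equivariant, and sends attracting points to attracting eigenlines [GW]. By minimality of $\partial\Gamma'$, its image lies in $\mathbb P(V)$. So the attracting and repelling eigenlines of every nontrivial element lie in $V$. The representation into $\mathrm{PGL}(V)$ therefore has translation lengths $\ell_\varrho$.
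* If a line is preserved, pass to the dual representation, which has the same $\ell_\varrho$.

The translation lengths of nontrivial elements under $j$ are bounded below. So $j$ is discrete and faithful, and hence cocompact. These lengths are at most $\kappa\ell_0$. So the closed geodesics of the closed hyperbolic surface $j(\Gamma')\backslash\mathbb H^2$ have exponential growth rate at least $1/\kappa>1$. This contradicts the prime geodesic theorem, and Theorem D follows. ∎

## References

[BO] U. Bunke, M. Olbrich, *The spectrum of Kleinian manifolds*, J. Funct. Anal. 172 (2000).

[CZZ] R. Canary, T. Zhang, A. Zimmer, *Patterson–Sullivan measures for transverse subgroups*, J. Mod. Dyn. 20 (2024); arXiv:2304.11515.

[CHH] M. Cowling, U. Haagerup, R. Howe, *Almost $L^2$ matrix coefficients*, J. Reine Angew. Math. 387 (1988).

[DKO] S. Dey, D. M. Kim, H. Oh, *Ahlfors regularity of Patterson–Sullivan measures of Anosov groups and applications*, arXiv:2401.12398.

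[EFLO] S. Edwards, M. Frączyk, M. Lee, H. Oh, *Infinite volume and atoms at the bottom of the spectrum*, C. R. Math. 362 (2024).

[EO] S. Edwards, H. Oh, *Temperedness of $L^2(\Gamma\backslash G)$ and positive eigenfunctions in higher rank*, Comm. Amer. Math. Soc. 3 (2023).

[FO] M. Frączyk, H. Oh, *Zariski dense non-tempered subgroups in higher rank of nearly optimal growth*, arXiv:2410.19551.

[GW] O. Guichard, A. Wienhard, *Anosov representations: domains of discontinuity and applications*, Invent. Math. 190 (2012).

[He] S. Helgason, *Geometric Analysis on Symmetric Spaces*, 2nd ed., Amer. Math. Soc., 2008.

[KLP1] M. Kapovich, B. Leeb, J. Porti, *Anosov subgroups: dynamical and geometric characterizations*, Eur. J. Math. 3 (2017); *A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings*, Geom. Topol. 22 (2018).

[KLP2] M. Kapovich, B. Leeb, J. Porti, *Dynamics on flag manifolds: domains of proper discontinuity and cocompactness*, Geom. Topol. 22 (2018).

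[KMO] D. M. Kim, Y. Minsky, H. Oh, *Tent property of the growth indicator functions and applications*, Geom. Dedicata 218 (2024).

[Ko] B. Kostant, *On convexity, the Weyl group and the Iwasawa decomposition*, Ann. Sci. École Norm. Sup. 6 (1973).

[La] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).

[Li] Q. Li, *Nilpotent Higgs bundles and the Hodge metric on the Calabi–Yau moduli*, arXiv:2005.13939.

[LWW] C. Lutsko, T. Weich, L. L. Wolf, *Polyhedral bounds on the joint spectrum and temperedness of locally symmetric spaces*, arXiv:2402.02530.

[Pa] S. J. Patterson, *The Laplacian operator on a Riemann surface*, Compositio Math. 31 (1975).

[Sa] A. Sambarino, *A report on an ergodic dichotomy*, Ergodic Theory Dynam. Systems 44 (2024).

[SV] Y. Sakellaridis, A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).

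[Ti] J. Tits, *Représentations linéaires irréductibles d'un groupe réductif sur un corps quelconque*, J. Reine Angew. Math. 247 (1971).

[WW] T. Weich, L. L. Wolf, *Absence of principal eigenvalues for higher rank locally symmetric spaces*, Comm. Math. Phys. 403 (2023).

[Wo] L. L. Wolf, *The limit cone and bounds on the growth indicator function*, arXiv:2511.06996.

[YZ] Z. Yao, J. Zhang, *Non-Hitchin Borel Anosov representations from surface groups to $\mathrm{SL}_{3k}\mathbb R$*, arXiv:2609.12809.
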